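\documentclass[12pt]{amsart}
\usepackage{amssymb,a4wide,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{examples}[theorem]{Examples}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\shA}{\mathcal{A}}
\newcommand{\shF}{\mathcal{F}}
\newcommand{\shG}{\mathcal{G}}
\newcommand{\shH}{\mathcal{H}}
\newcommand{\shM}{\mathcal{M}}
\newcommand{\shO}{\mathcal{O}}
\newcommand{\shQ}{\mathcal{Q}}
\newcommand{\shS}{\mathcal{S}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Lie}{\operatorname{Lie}}
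\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\dR}{\mathrm{dR}}

\begin{document}
\title[Quantum Cohomology of Perverse Curves]{Quantum Cohomology of Perverse Curves and the Schottky Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A type III degeneration of K3 surfaces with $g+1$ components gives a perverse curve, and rational curves in the total space define a quantum connection on its cohomology.
For every projective degeneration with simplicial dual complex, we prove that this is the Gauss--Manin connection of a family of curves of genus $g$.
The Hessian of the Gromov--Witten potential is the period matrix of that family, so it satisfies all Schottky relations.
\end{abstract}

\maketitle

\section*{Introduction}
Mirror partners for curves of genus $g\ge2$ have been studied in \cite{GKR17}, \cite{Ru13}, \cite{Ca20}, \cite{AEK21}.
They are governed by a configuration $Z$ of $3g-3$ rational curves with $2g-2$ triple points, arising as the singular locus of a normal crossing fibre in a threefold.
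Ruddat calls $Z$ with its sheaf $\shF_Z$ of vanishing cycles a \emph{perverse curve}.
The groups $\HH^0(Z,\shF_Z)$ and $\HH^2(Z,\shF_Z)$ correspond to $H^{1,0}$ and $H^{0,1}$ of the genus $g$ curve.
In \cite[\S1.3]{Ru13} he anticipates a quantum cohomology that mixes these two groups into a variation of Hodge structure.
Mirror symmetry then predicts that this variation comes from a family of Jacobians, a condition of codimension $(g-2)(g-3)/2$.
We prove this prediction for degenerations of K3 surfaces.

Let $f:X\to B$ be a morphism from a smooth complex projective threefold to a smooth curve, with general fibre a K3 surface.
Let $Y=f^{-1}(0)=Y_0\cup\dots\cup Y_g$ be a Kulikov fibre of type III.
Thus $Y$ is a reduced simple normal crossing divisor with a triple point, and $K_X$ is trivial on the preimage $X_\Delta$ of a small disc $\Delta$ around $0$.
We assume throughout that the intersections $Y_I=\bigcap_{i\in I}Y_i$ are connected, and we set $Y_\emptyset=X$.

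The $Y_i$ are rational and the dual complex of $Y$ is a simplicial $2$-sphere, which we orient.
Its edges $e=\{i,j\}$ index the components $Z_e\cong\PP^1$ of $Z=\Sing Y$, and its triangles $v=\{i,j,k\}$ index the triple points.
The triple points and the $Z_e$ are the vertices and edges of a planar trivalent graph $\Gamma$.
Let $c_i\in H_1(\Gamma,\ZZ)$ be the boundary of the face that belongs to $Y_i$.
The $c_i$ generate $H_1(\Gamma,\ZZ)$ with the single relation $\sum c_i=0$.
Write $\HH^k=\HH^k(Z,\shF_Z\otimes\CC)=H^{k+2}(X_\Delta,X_t;\CC)$, where $X_t$ is a nearby fibre.
Then $\HH^0$ is generated by the classes $Y_i$ with the single relation $\sum Y_i=0$, and $\HH^2$ is its dual.

Choose a rational polyhedral cone in $H_2(X,\mathbb R)$ that contains the classes of all compact curves in $X_\Delta$ and has the same span as they do.
We require some ample class to be positive on its nonzero elements.
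Let $P$ be its monoid of lattice points and $\Lambda=\CC[[P]]$, with monomials $Q^\beta$ and maximal ideal $\fm$.
For $H\in H^2(X,\CC)$ put $\partial_HQ^\beta=(H\cdot\beta)Q^\beta$.
Let $N_\beta$ be the genus zero Gromov--Witten invariant of $X$ in class $0\neq\beta\in P$.

\begin{definition}
The \emph{quantum connection} of the perverse curve is $\nabla_H=\partial_H+H*$ on $(\HH^0\oplus\HH^2)\otimes\Lambda$, with Hodge filtration $F^1=\HH^0\otimes\Lambda$.
Here $H*$ kills $\HH^2$ and sends $Y_i$ to the linear form
$$Y_j\longmapsto HY_iY_j+\sum_\beta N_\beta\,(H\cdot\beta)(Y_i\cdot\beta)(Y_j\cdot\beta)\,Q^\beta .$$
\end{definition}

On the other side, let $C_0$ be the stable curve with rational components and dual graph $\Gamma$.
On a nearby smooth curve, each $c\in H_1(\Gamma,\ZZ)$ determines a holomorphic form $\omega_c$ with period $2\pi\sqrt{-1}\,c(e)$ over the vanishing cycle of $e$.
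The exponentiated period matrix is the symmetric pairing $q(c,c')=\exp\int_{c'}\omega_c$.
If $t_e$ are smoothing parameters of the nodes, then $q(c,c')$ is $\prod_et_e^{c(e)c'(e)}$ times a holomorphic unit on the Kuranishi space of $C_0$.
It can therefore be pulled back to any formal smoothing of $C_0$.

\begin{theorem}\label{main}
There is a deformation $C$ of $C_0$ over $\Lambda$, with smooth generic fibre, that has the following properties.
\begin{enumerate}
\item The quantum connection of the perverse curve is isomorphic to the Gauss--Manin connection on $H^1_\dR(C/\Lambda)$, compatibly with the Hodge filtrations.
\item For all $0\le i,j\le g$, the periods of $C$ are
$$q(c_i,c_j)=(-1)^{Y_i^2Y_j}\,Q^{-Y_iY_j}\exp\Big(-\sum_\beta N_\beta\,(Y_i\cdot\beta)(Y_j\cdot\beta)\,Q^\beta\Big).$$
\item $C$ is a hyperplane section of a flat deformation $S\subset\PP^g_\Lambda$ of the Stanley--Reisner surface of the dual complex of $Y$.
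The generic fibre of $S$ is a normal surface of degree $2g-2$ with trivial dualizing sheaf and $H^1(\shO)=0$.
\end{enumerate}
\end{theorem}
\begin{proof}
See \S\ref{S-proof}.
\end{proof}

The $3g-3$ functions $t_{ij}=(-1)^{Y_i^2Y_j}q(c_i,c_j)^{-1}$, for $\{i,j\}$ an edge, are coordinates on the Kuranishi space.
So the equations (2) for adjacent components give the mirror map explicitly and determine $C$.
The equations for disjoint components are $(g-2)(g-3)/2$ nonlinear differential equations for the Gromov--Witten potential.
They are the equations of the Jacobian locus near $C_0$.

Results of this kind are known as local mirror symmetry when the threefold is toric \cite{CKYZ99}, see also \cite{KL16} for quotients of toric threefolds of infinite type.
Their mirror curves lie on toric or abelian surfaces.
Alexeev, Arg\"uz and Bousseau \cite{AAB24} relate non-toric threefolds to polarized log Calabi--Yau surfaces.
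Auroux, Efimov and Katzarkov \cite{AEK21} prove homological mirror symmetry for all trivalent graphs, using a Floer theory on $Z$ that leaves out the curves of the ambient threefold.
To our knowledge, Thm.~\ref{main} is the first general period formula of this kind that needs neither a torus action nor a presentation as a complete intersection.

The proof constructs $S$ from the Gromov--Witten theory of $X$.
We deform $X$ to the normal cones of all the $Y_i$ at once.
The resulting space has a torus action, and its shift operators provide the coordinates of $\PP^g$.
The use of shift operators on such a space is taken from Iritani's work on blow-ups \cite{Ir23}, which follows ideas of Teleman \cite{Te14}.
The Weyl algebra action in Lemma~\ref{shift} is an abelian case of the Coulomb branch action of \cite{CCL25}.
For a smooth divisor, a related Fourier transform of the quantum connection appears in \cite{PS23}.

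\begin{examples}\label{examples}
The calculations are in \S\ref{appendix}.
\begin{enumerate}
\item The eight convex polyhedra with equilateral triangular faces give degenerations with $g=3,\dots,9$ and $g=11$.
For each of them, the generic fibre of $C$ is the \emph{general} curve of genus $g$.
Thus a single threefold computes the whole period map of $\shM_g$.
These are exactly the genera $g\ge3$ in which the general curve is a hyperplane section of a K3 surface \cite{MM83}, \cite{Mu88}.
\item For $g=4$ there is one equation, the Schottky--Igusa relation.
For the triangular bipyramid, one of its first coefficients reads $N_\beta=-N_E-N_{E'}$.
Here $\beta$ is the class of a pencil of conics on a component and $E,E'$ are lines not contained in $Z$.
This matches the contributions $-2$ of a pencil and $1$ of a rigid line.
\item For $g=10$, the classes of the $27$ double curves are always linearly dependent in $H_2(X,\mathbb Q)$.
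This is mirror to the fact that the general curve of genus $10$ is not a hyperplane section of a K3 surface.
\end{enumerate}
\end{examples}

We expect that $S$ is the intrinsic mirror K3 surface of \cite{GS19}.
We do not prove this, nor that the singularities of its generic fibre are rational double points.

\section{Differential equations from a normal crossing degeneration}
\label{S-equations}
We use even cohomology with complex coefficients, graded by half the degree.
We set $Q^\beta=0$ if $f_*\beta\ne0$.
For $X$ and all varieties over it, we replace the cohomology by its image in the cohomology of the part over $\Delta$.
The remaining stable maps lie over single points of $B$, so quantum products and fundamental solutions descend to these quotients and involve only $\beta\in P$.
In particular $\sum Y_i=0$, $c_1(X)=0$ and $H^6(X)=0$.

The fundamental solution $M_X(\tau)$ is given by
$$(M_X(\tau)\alpha,\alpha')=(\alpha,\alpha')+\sum_{(\beta,n)\ne0}\frac{Q^\beta}{n!}\Big\langle\alpha,\tau,\dots,\tau,\frac{\alpha'}{z-\psi}\Big\rangle_{0,n+2,\beta}.$$
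It satisfies $z\partial_sM_X(\tau+s\phi)=M_X(\tau+s\phi)\circ(\phi\,*)$.
We write $\hat H=H+z\partial_H$.

\subsection{The cohomology of the strata}
For $n\in\ZZ^{g+1}$ let $I(n)=\{i\mid n_i<0\}$, and put
$$\shG=\bigoplus_{n\in\ZZ^{g+1}}H^*(Y_{I(n)})[z].$$
We write $[\alpha]_n$ for an element of the $n$th summand and $\delta_i$ for the unit vectors.
Define
$$
a_i[\alpha]_n=\begin{cases}[\alpha]_{n+\delta_i}&n_i\ge0,\\ [\iota_*\alpha]_{n+\delta_i}&n_i=-1,\\ [(Y_i+(n_i+1)z)\alpha]_{n+\delta_i}&n_i\le-2,\end{cases}
\qquad
\theta_i[\alpha]_n=\begin{cases}[(Y_i+n_iz)\alpha]_{n-\delta_i}&n_i\ge1,\\ [\iota^*\alpha]_{n-\delta_i}&n_i=0,\\ [\alpha]_{n-\delta_i}&n_i\le-1,\end{cases}
$$
where $\iota$ is the inclusion of one stratum in the other.
Then $[\theta_i,a_i]=z$, and operators with different indices commute.

Let $\shH=\shG[z^{-1}][[P]]$, and let $\shH_-\subset\shH$ be the part with only negative powers of $z$.
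We give $Q^\beta z^s[\alpha]_n$ the \emph{degree} $s+\deg\alpha+\sum\max(n_i,0)$.
So $a_i$ and $\hat H$ have degree $1$, and $\theta_i$ has degree $0$.
Its $i$th \emph{weight} is $n_i-Y_i\cdot\beta$, which is the eigenvalue of $(a_i\theta_i-\hat Y_i)/z$.
The sum of the weights is $\sum n_i$, and we call it the \emph{total weight}.
Finally, let $\rho:\shH\to H^*(X)[z^{\pm1}][[P]]$ be the linear map
$$\rho[\alpha]_n=(Y_{I(n)}\hookrightarrow X)_*\Big(\alpha\prod_{i}\prod_{n_i<c<0}(Y_i+cz)\Big).$$
It satisfies $\rho a_i=\rho$ and commutes with $\hat H$.
On total weight zero it preserves the degree.

\begin{proposition}\label{lattice}
There is a closed $\Lambda[z]$-submodule $L\subset\shH$ with the following properties.
\begin{enumerate}
\item $\shH=L\oplus\shH_-$, and $L$ reduces to $\shG$ modulo $\fm$.
\item $L$ is homogeneous for the degree and the weights, and is preserved by all $a_i,\theta_i,\hat H$.
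\item The unique $J\in L\cap([1]_0+\shH_-)$ satisfies $\rho(J)=M_X(\tau)1$ for some $\tau=\sum\tau_iY_i$ with $\tau_i\in\fm$.
\end{enumerate}
\end{proposition}
By uniqueness, $J$ has degree and weights zero.
The next three subsections prove the proposition.

\subsection{Shift operators}
Let $\fX$ be the fibre product over $X$ of the blow-ups of $X\times\mathbb A^1$ in $Y_i\times0$, for $0\le i\le g$.
It is smooth because $Y$ has normal crossings, and it is projective over $\mathbb A^{g+1}$.
The torus $\TT=(\CC^*)^{g+1}$ acts on it, with equivariant parameters $\lambda_i$.
Let $V_i$ be the $i$th exceptional divisor, and let $U_i,T_i$ be the strict transforms of $Y_i\times\mathbb A^1$ and $X\times0$.
Then
$$U_i+V_i=Y_i,\qquad T_i+V_i=\lambda_i.$$
The fixed components are $F_K=\bigcap_{i\in K}(U_i\cap V_i)\cap\bigcap_{i\notin K}T_i\cong Y_K$.
On $F_K$ we have $T_i=0$ for $i\in K$ and $U_i=0$ for $i\notin K$.

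For $\alpha\in H^*(Y_I)$, let $\iota_I\alpha\in H^*_\TT(\fX)$ be obtained by pulling back to $\bigcap_{i\in I}U_i$ and pushing forward.
The locally closed strata cut out by the $U_i$ retract to the fixed components, so
\begin{equation}\label{basis}
H_\TT^*(\fX)=\bigoplus_I\iota_IH^*(Y_I)[\lambda].
\end{equation}

A curve class $d$ with image $\beta$ in $X$ is given the Novikov monomial $Q^\beta\prod\eps_i^{U_i\cdot d}$.
For fixed $\beta$ the exponents are bounded below, because $U_i$ is nef over $X$.
Their sum is $c_1(\fX)\cdot d$.
With $\deg\eps_i=1$ and $\deg Q^\beta=0$ the quantum product is homogeneous, so each of its $Q^\beta$-coefficients is a Laurent polynomial in $\eps$.

Put $\shQ=H^*_\TT(\fX)[z,\eps^{\pm1}]$.
For $\sigma\in\fm H^*_\TT(\fX)[\eps^{\pm1}][[P]]$, the equivariant fundamental solution of $\fX$ is an injection
$$M(\sigma):\shQ[[P]]\longrightarrow\bigoplus_KH^*(F_K)\otimes\CC(\lambda,z)[[\eps]][\eps^{-1}][[P]].$$
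We call its image $L(\sigma)$.
On the target we have the operators $\hat H$ and $\hat U_i=U_i+z\eps_i\partial_{\eps_i}$.
We also have the shift operator $\shS_i$.
On $F_K$ it substitutes $\lambda_i-z$ for $\lambda_i$ and then multiplies by
$$T_i\quad\text{if }i\notin K,\qquad\qquad\frac{\eps_iV_i}{U_i+z}\quad\text{if }i\in K.$$
Define
\begin{equation}\label{weyl}
a_i=\eps_i+\shS_i,\qquad\theta_i=\shS_i^{-1}\lambda_i-1,\qquad\text{so that}\quad\lambda_i=(a_i-\eps_i)(\theta_i+1).
\end{equation}
Again $[\theta_i,a_i]=z$.
Since $\hat U_i$ commutes with the shift operators, $\hat U_i-\eps_i\theta_i$ commutes with all $a_j$ and $\theta_j$.

\begin{lemma}\label{shift}
The operators $\hat H,\hat U_i,a_i,\theta_i$ preserve $L(\sigma)$.
On $L(\sigma)/zL(\sigma)$ they are linear over the quantum cohomology ring of $\fX$ at $\sigma$.
\end{lemma}
\begin{proof}
The divisor equation shows that $\hat H$ and $\hat U_i$ preserve $L(\sigma)$.

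For the other operators we use \cite[Def.~3.13, Thm.~3.14]{Ir17}.
Let $k$ be a cocharacter of a torus acting on a smooth projective variety.
Consider the operator which, on a fixed component $F$, substitutes $\lambda-kz$ for $\lambda$ and then multiplies by
$$\prod_w\frac{\prod_{c\le0}(w+cz)}{\prod_{c\le-w\cdot k}(w+cz)}$$
and by the Novikov monomial of a class $d_F$.
Here $w$ runs through the equivariant Chern roots of the normal bundle of $F$.
The class $d_F$ satisfies $D\cdot d_F=(D|_{F_{\min}}-D|_F)\cdot k$ for equivariant divisor classes $D$, where $F_{\min}$ is the $k$-fixed component with positive normal weights.
The theorem says that this operator preserves the image of non-localized cohomology under the fundamental solution.

We apply it to the compactification of $\fX$ obtained by replacing each $\mathbb A^1$ with $\PP^1$.
Let $\bar M$ be its fundamental solution, and let $\nu_i$ be the Novikov variable for the degree over the $i$th $\PP^1$.
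Setting $\nu=0$ and restricting to $\fX$ recovers $M(\sigma)$.
For $k=\delta_i$ we find that $\shS_i$ preserves $L(\sigma)$.

For $k=-\delta_i$ the operator is $\nu_i\shS_i^{-1}$ on the components with finite $i$th coordinate.
Let $\phi$ be a class on the compactification, and let $\phi_0$ be its product with the divisor where the $i$th coordinate vanishes.
Then $\phi_0$ restricts to $\lambda_i\phi$ on $\fX$.
Modulo $\nu_i$ the $i$th coordinate is constant on stable maps, so $\bar M\phi_0$ vanishes modulo $\nu_i$ on the components with infinite $i$th coordinate.
Its image under the operator is thus divisible by $\nu_i$, hence of the form $\nu_i\bar M\phi'$.
Dividing by $\nu_i$ and setting $\nu=0$ gives $\shS_i^{-1}\lambda_iM(\sigma)\phi\in L(\sigma)$.

Finally, all four operators preserve $L(\sigma+s\phi)$ for a formal variable $s$.
They commute with $z\partial_s$, which acts modulo $z$ as $\phi\,*$.
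\end{proof}

\subsection{Curves contracted in $X$}
Let $M_0$ be the reduction of $M(\sigma)$ modulo $\fm$.
It counts the curves in the fibres of $\fX\to X$.

\begin{lemma}\label{fibre}
There is a $\CC[z,\eps^{\pm1}]$-linear isomorphism $\shG[\eps^{\pm1}]\cong M_0(\shQ)$ that preserves degrees, commutes with $a_i,\theta_i,H$, and sends $[1]_0$ to $M_0(1)$.
It identifies $z\eps_i\partial_{\eps_i}$ with $\hat U_i-\eps_i\theta_i$.
For $\eps=(1,\dots,1)$, the map $\rho$ corresponds to the restriction of classes in $\shQ$ to the fibre $X$ over $(1,\dots,1)\in\mathbb A^{g+1}$.
\end{lemma}
\begin{proof}
Put
$$h_i=\sum_{s\ge0}\eps_i^s\,\frac{\prod_{c=0}^{s-1}(V_i-cz)}{\prod_{c=1}^s(U_i+cz)(T_i+cz)} .$$
On each $F_K$ we regard $h_i$ as a series in $\eps_i$ whose coefficients are rational functions of independent variables $Y_i,\lambda_i,z$.
Comparing coefficients gives $\shS_ih_i=(T_i+z\eps_i\partial_{\eps_i})h_i$ and $\hat U_i\shS_ih_i=\eps_i(V_i-z\eps_i\partial_{\eps_i})h_i$.
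Hence
\begin{equation}\label{hyper}
\eps_i\theta_ih_i=\hat U_ih_i,\qquad a_i\theta_ih_i=Y_ih_i .
\end{equation}
For $i\notin K$, the numerators of $\theta_ih_i$ are divisible by $V_i=Y_i$.
For $\alpha\in H^*(Y_I)$, let $\alpha_K\in H^*(Y_K)$ be the pushforward of $\alpha|_{Y_{I\cup K}}$.
We claim that
\begin{equation}\label{M0}
\Big(\prod_{i\in I}\eps_i^{-1}\Big)M_0(\iota_I\alpha)\big|_{F_K}=\alpha_K\prod_{i\notin I}h_i\prod_{i\in I\cap K}\theta_ih_i\prod_{i\in I\setminus K}\frac{\theta_ih_i}{Y_i}.
\end{equation}

Consider a fibre class whose monomial involves exactly the $\eps_i$ with $i\in K'$.
Its curves lie in $\bigcap_{i\in K'}V_i$, in the fibres of a $(\PP^1)^{K'}$-bundle.
The moduli space and its obstruction theory form the associated bundle of those for the toric variety $(\operatorname{Bl}_0\CC^2)^{K'}$.
The restriction of $\iota_I\alpha$ to $\bigcap_{i\in K'}V_i$ is $\prod_{i\in I\cap K'}U_i$ times a class from the base of the bundle.
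So the coefficient is computed by the equivariant toric mirror theorem \cite[Thm.~1.1]{Ir17}.
There is no mirror map, since $h_i=1+O(z^{-2})$ and $\hat U_ih_i=U_i+O(z^{-1})$.
Each factor therefore contributes $\hat U_ih_i$ if $i\in I$ and $h_i$ otherwise.
This proves \eqref{M0}.

For $n\in\{0,-1\}^{g+1}$, send $[\alpha]_n$ to the class \eqref{M0} with $I=I(n)$.
By \eqref{hyper}, this respects the action of $\theta_i$ when $n_i=0$ and of $a_i$ when $n_i=-1$.
These generators and relations present $\shG$ as a module over the Weyl algebra, so we obtain a homomorphism $\shG[\eps^{\pm1}]\to M_0(\shQ)$.

Let $\lambda_i$ act on the source by \eqref{weyl}, and filter the source by $\sum\max(n_i,-1-n_i)$.
On the associated graded module, $\lambda_i$ sends $[\alpha]_n$ to $[\alpha]_{n+\delta_i}$ if $n_i\ge0$, and to $-\eps_i[\alpha]_{n-\delta_i}$ if $n_i<0$.
So the source is freely generated over $\CC[\lambda,z,\eps^{\pm1}]$ by the cohomology groups with $n\in\{0,-1\}^{g+1}$.
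By \eqref{basis} the homomorphism is bijective.

The operator $\hat U_i-\eps_i\theta_i$ kills the classes \eqref{M0} and commutes with the Weyl algebra, so it is $z\eps_i\partial_{\eps_i}$.
For $\eps=1$, both $\rho$ and the restriction kill the multiples of $\lambda_i$, and they agree on the generators.
\end{proof}

\subsection{Proof of Prop.~\ref{lattice}}
The matrix $M'=M_0^{-1}M(0)$ satisfies $z\partial_HM'+HM'=M'\circ(H*)$.
For an ample $H$ and $\beta\neq0$, the operator $z(H\cdot\beta)+\operatorname{ad}H$ has an inverse that is polynomial in $z^{-1}$.
By induction, the $Q^\beta$-coefficients of $M'$ are Laurent polynomials in $z$ and $\eps$.
The differential equation in $\sigma$ gives the same for $M_0^{-1}M(\sigma)$.
By Lemma~\ref{fibre}, $L(\sigma)$ is therefore contained in $\tilde\shH=\shG[z^{-1},\eps^{\pm1}][[P]]$.
It reduces to $\shG[\eps^{\pm1}]$ modulo $\fm$, so it is complementary to the part $\tilde\shH_-$ with negative powers of $z$.

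We choose $\sigma$ of degree $1$, and $m\in1+\fm\shQ[[P]]$ of degree $0$, such that
\begin{equation}\label{normal}
J:=M(\sigma)m\in[1]_0+z^{-1}\tilde\shH_- .
\end{equation}
This can be done order by order.
Indeed, adding $Q^\beta\sigma_\beta$ to $\sigma$ and $Q^\beta m_\beta$ to $m$ changes $J$ to leading order by $Q^\beta M_0(\sigma_\beta/z+m_\beta)$, and these terms fill $Q^\beta z^{-1}\shG[\eps^{\pm1}]$.

Let $E$ be one of the operators $(a_i\theta_i-\hat Y_i)/z$ or $(\hat U_i-\eps_i\theta_i)/z$.
They measure the weights and the exponents of $\eps$.
So $E$ preserves $\tilde\shH_-$ and kills $[1]_0$, while $zE$ preserves $L(\sigma)$ by Lemma~\ref{shift}.
Hence
$$zEJ\in L(\sigma)\cap\tilde\shH_-=0.$$
By the same lemma, $zE$ is linear over the quantum cohomology ring on $L(\sigma)/zL(\sigma)$.
This module is generated by $J$, so $zE$ vanishes on it.
Thus $E$ itself preserves $L(\sigma)$, and it commutes with the projection to $L(\sigma)$ along $\tilde\shH_-$.
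It follows that $L=L(\sigma)\cap\shH$ contains $J$ and satisfies (1) and (2).

Near the fibre over $(1,\dots,1)$, the family $\fX\to\mathbb A^{g+1}$ is trivial.
So the restriction to this fibre takes $M(\sigma)$ to $M_X(\sigma|_X)$ and $M_0$ to the identity.
Setting $\eps=1$, we get $\rho(J)=M_X(\tau)(m|_X)$ with $\tau=\sigma|_X$.

As $\rho(J)$ has degree $0$, its coefficient of $z^{-s}$ lies in $H^{2s}(X)$.
By \eqref{normal}, the terms of $J$ with $n=0$ contribute $1+O(z^{-2})$.
Every other term has some $n_i<0$, so it contributes a class pushed forward from some $Y_i$.
Hence $\rho(J)=1+z^{-1}\sum\tau_iY_i+O(z^{-2})$ with $\tau_i\in\fm$.
Since $M_X(\tau)=\mathrm{id}+O(z^{-1})$, this forces $m|_X=1$, and then $\tau=\sum\tau_iY_i$.
\qed

\subsection{Restriction to a double curve}
Let $e=\{i,j\}$ be an edge, contained in the triangles $\{i,j,k\}$ and $\{i,j,l\}$.
Put $Q_e=Q^{Z_e}$, $b_i=Y_i\cdot Z_e$ and $b_j=Y_j\cdot Z_e$, so that $b_i+b_j=-2$.
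We keep this notation from now on.
In $\mathbb K=\CC(\lambda)[[\eps]][\eps^{-1}]$ we write $\sim$ for equality up to a factor in $\CC(\lambda)[[\eps]]$ with constant term $1$.

\begin{lemma}\label{double}
There are an algebra $A=\mathbb K[[P]][p]/(p^2-Q_e(\kappa+\kappa'p))$ with $\kappa,\kappa'\in\mathbb K[[P]]$, and a $\Lambda$-linear map $\chi:L/zL\to A$ with $\chi(J)=1$.
The map $\chi$ turns $a_m,\theta_m$ into multiplication by elements $\bar a_m,\bar\theta_m$.
Modulo $\fm$ we have $\bar a_m\bar\theta_m=(Y_m\cdot Z_e)p$, and modulo $(\fm,p)$ we have
$$\bar\theta_m\sim-\frac{\lambda_m}{\eps_m}\ \ (m\in e),\qquad \bar a_m\sim\lambda_m\ \ (m\notin e),\qquad
\kappa\sim\lambda_k\lambda_l\Big(-\frac{\lambda_i}{\eps_i}\Big)^{-b_i}\Big(-\frac{\lambda_j}{\eps_j}\Big)^{-b_j}.$$
\end{lemma}
\begin{proof}
Let $M^{\mathrm{tw}}$ be the fundamental solution of $F=F_e\cong\PP^1$, twisted by the inverse equivariant Euler class of its normal bundle.
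In the virtual localization formula, the parts of a curve that leave $F$ act as descendant insertions in this twisted theory.
Hence the equivariant Givental cone, restricted to $F$ and expanded at $z=0$, lies in the twisted cone, see \cite{Gi98}, \cite[Thm.~2]{Br14}, \cite[\S4]{Ir23}.
For the tangent spaces this means
$$M(\sigma)|_F=M^{\mathrm{tw}}(\sigma')\circ\mathsf R(z),$$
where $\mathsf R(z)$ is a power series in $z$.
Modulo $\fm$ and $\eps$, the class $\sigma'\in H^*(F)\otimes\mathbb K[[P]]$ is zero and $\mathsf R$ is the restriction.

Let $A$ be the twisted quantum cohomology ring at $\sigma'$, and let $p$ be the point class.
Let $\chi$ be induced by $\mathsf R(0)$, divided by the image of $J$, which is a unit.
The Novikov monomial of $F$ is $Q_e\eps_i^{b_i}\eps_j^{b_j}$.
A normal line bundle of weight $w$ and degree $b$ contributes $w^{-b-1}$ to $\langle p,p,p\rangle_{0,3,1}$ and $w^{-1}$ to the pairing $(1,p)$.
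So it contributes $w^{-b}$ to $\kappa$.
The summands that can have nonzero degree are $T_k,T_l,U_i,U_j$.
Their weights are $\lambda_k,\lambda_l,-\lambda_i,-\lambda_j$ and their degrees are $-1,-1,b_i,b_j$.
This gives the presentation of $A$.

By the divisor equation, $\hat Y_m$ and $\hat U_m$ become multiplication by $Y_m|_F+\partial_{Y_m}\sigma'$ and $U_m|_F+\eps_m\partial_{\eps_m}\sigma'$.
On $L$ we have $\eps_m\theta_m=\hat U_m$.
Modulo $zL$ we have $a_m\theta_m=\hat Y_m$, so \eqref{weyl} gives $a_m=\lambda_m+\eps_m-\hat Y_m+\hat U_m$.
The remaining assertions follow.
\end{proof}

\section{From differential equations to curves}
In this section all polynomial rings, localizations and linear spans over $\Lambda$ are $\fm$-adically completed.
We use Nakayama's lemma in the following form.
If a map between completed free $\Lambda$-modules is surjective modulo $\fm$, then it is split surjective, and its kernel reduces to the kernel modulo $\fm$.

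\subsection{The mirror surface}
Let $R$ be the degree zero part of $L$.
The degree zero part of $\shG$ is $\CC[\theta]\cdot[1]_0$, the Stanley--Reisner ring of the dual complex.
So $R=\Lambda[\theta]J$ is a quotient ring of $\Lambda[\theta]$ and a flat deformation of the Stanley--Reisner ring.
Its ideal is homogeneous for the weights, and in particular for the $\theta$-degree.
It defines a flat subscheme $S\subset\PP^g_\Lambda$.

For an edge or triangle $I$, a subscript $I$ denotes localization at the $\theta_i$ with $i\in I$.
Let $S_I$ be the corresponding affine open set in the formal completion of $S$.
The module $\shG_e$ is built from the cohomology of $Z_e$ and of its two triple points.
Over the localized Weyl algebra it is generated by $[1]_0$, whose annihilator is generated by
\begin{equation}\label{classical}
\theta_m\ \ (m\ne i,j,k,l),\quad\theta_k\theta_l,\quad a_i\theta_i-b_ia_k\theta_k,\quad a_j\theta_j-b_ja_k\theta_k,\quad a_k\theta_k-a_l\theta_l .
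\end{equation}
Indeed, these relations hold.
With $p=a_k\theta_k$, they imply that $p^2$, $\theta_kp$ and $\theta_lp$ kill the generator.
This cuts each weight space down to its size in $\shG_e$.
We also have $H[1]_0=(H\cdot Z_e)a_k\theta_k[1]_0$.

Let $\xi$ be a continuous derivation of $R_I$ that lifts $\partial_H$.
We call it \emph{vertical} if $H=0$.
Put $W=\sum a_m\theta_m$ and $\xi W=\sum a_m\xi(\theta_m)$, always with the $a_m$ written on the left.
We call $\xi$ \emph{admissible} if $\hat HJ=(\xi W+z\dv\xi)J$ for some element $\dv\xi\in R_I$.
The commutation relations then give
\begin{equation}\label{star}
\hat H(rJ)=\big(\xi W\cdot r+z\,\xi(r)+z\,r\dv\xi\big)J\qquad\text{for all }r\in R_I.
\end{equation}
In particular, the admissible vertical derivations form an $R_I$-module, with $\dv(r\xi)=\xi(r)+r\dv\xi$.

\begin{lemma}\label{local}
There are $x\equiv\theta_k$ and $y\equiv\theta_l$ modulo $\fm$, both of $\theta$-degree one, such that
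$$R_e=\Lambda[\theta_i^{\pm1},\theta_j^{\pm1},x,y]\big/\big(xy-Q_e\theta_i^{-b_i}\theta_j^{-b_j}\big).$$
Every derivation of $R_e$ that lifts some $\partial_H$ is admissible.
\end{lemma}
\begin{proof}
By Nakayama's lemma, the $a_mJ$ generate the degree one part of $L_e/zL_e$ over $R_e$, and the relations among them modulo $\fm$ lift.
Thus the last three relations in \eqref{classical}, and the formula for $H[1]_0$, lift to equations
$$\hat HJ=\Big(\sum a_m\xi_m+zr_0\Big)J,\qquad \xi_m,r_0\in R_e.$$
Each such equation implies \eqref{star} with $\dv\xi=r_0$, where $\xi(r)$ is computed by the chain rule from $\theta_m\mapsto\xi_m$ and any expression of $r$ in the $\theta_m$.
All other terms in \eqref{star} depend only on $r$.
So $\xi$ is a well-defined admissible derivation.
We obtain admissible derivations that are congruent modulo $\fm$ to
\begin{equation}\label{fields}
\theta_i\partial_{\theta_i}-b_ix\partial_x,\qquad\theta_j\partial_{\theta_j}-b_jx\partial_x,\qquad x\partial_x-y\partial_y,\qquad\partial_H+(H\cdot Z_e)x\partial_x .
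\end{equation}

As a flat deformation of a node, $R_e$ has the stated form with an equation $xy=G$, for some $G\in\fm\Lambda[\theta_i^{\pm1},\theta_j^{\pm1}]$ of $\theta$-degree two.
We must determine $G$.
Subtract multiples of the first two admissible derivations from the third, to obtain one, $\xi$, that kills $\theta_i$ and $\theta_j$.
Then $y\xi(x)+x\xi(y)=0$.
Comparing the coefficients of $x$ and $y$ in the basis $1,x^s,y^s$ shows that $\xi(R_e)\subset(x,y)$.
Hence $\xi W=a_kx-a_ly$ up to terms with coefficients in $(\fm,x,y)(x,y)$.

The elements $\bar\theta_i,\bar\theta_j$ in Lemma~\ref{double} are units, so $\chi$ extends to $L_e$ and gives a ring map $R_e\to A$.
Since $\chi(\xi W\,J)=0$, we have $y=ux$ in $A$ for a unit $u\equiv\bar a_k/\bar a_l$ modulo $(\fm,p)$.
Also $x\equiv p/\bar a_k$ modulo $\fm$.
So in $A$ we have
$$G=ux^2,\qquad x=\alpha_0+\alpha_1p,$$
with $\alpha_0\in\fm\mathbb K[[P]]$ and $\alpha_1$ a unit.

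Suppose that $G\in\fm^s+(Q_e)$ for some $s\ge1$.
Modulo $Q_e$ we have $x^2=\alpha_0^2+2\alpha_0\alpha_1p$, so $\alpha_0\in\fm^s+(Q_e)$.
The image of $G$ then lies in $\fm^{2s}+(Q_e,p)$.
But $\bar\theta_i,\bar\theta_j$ are algebraically independent over $\CC$ in $A/(\fm,p)$, as their leading terms show.
Hence $G\in\fm^{s+1}+(Q_e)$.

By induction, $G=Q_eG'$ and $\alpha_0\in(Q_e)$.
Now $G'\equiv\kappa/(\bar a_k\bar a_l)$ modulo $(\fm,p)$.
Comparing the terms of lowest order in $\eps$ gives $G'\equiv\theta_i^{-b_i}\theta_j^{-b_j}$ modulo $\fm$.
We rescale $y$ by a unit to make this an equality.

The fields \eqref{fields} are now derivations of $R_e$, and the first three are a basis of the vertical ones.
By Nakayama's lemma all vertical derivations are admissible, and hence so are all lifts of $\partial_H$.
\end{proof}

\begin{lemma}\label{form}
Let $(i,j,k)$ be positively oriented.
There is a unique relative logarithmic form $\hat\Omega$ on $R_e$ that is congruent to $\hat\Omega_0=\dlog\theta_i\wedge\dlog\theta_j\wedge\dlog x$ modulo $\fm$ and satisfies $\Lie_\xi\hat\Omega=(\dv\xi)\hat\Omega$ for all admissible $\xi$.
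These forms have $\theta$-degree zero and agree on the $R_v$.
\end{lemma}
\begin{proof}
The fields \eqref{fields} commute, preserve $\hat\Omega_0$, and have $\dv\xi\in\fm R_e$.
Choose lifts of the $\xi(\theta_m)$ to $\Lambda[\theta]_e$ and consider the operators $D_\xi=\hat H-\xi W$ on $L_e$.
Since $a_m$ commutes with functions of $\theta$ as $-z\partial_{\theta_m}$ does, we have $[D_\xi,D_{\xi'}]=zD_{[\xi,\xi']}$.
Applying this to $J$ gives $\xi(\dv\xi')=\xi'(\dv\xi)$ for any two of the fields \eqref{fields}.

Let $\zeta$ be the last field in \eqref{fields}, for an ample $H$ that is positive on $P\setminus0$.
It acts on the monomials of $\fm R_e$ with positive eigenvalues, so $\dv\zeta=\zeta(h)$ for a unique $h\in\fm R_e$.
For the other fields we get $\zeta(\dv\xi-\xi h)=0$, so $\dv\xi=\xi h$.
Thus $\hat\Omega=e^h\hat\Omega_0$ is a solution.

Two solutions on $R_e$ or on $R_v$ differ by a factor that is $1$ modulo $\fm$ and is killed by all the fields \eqref{fields}.
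Such a factor is $1$.
\end{proof}

Contracting $\hat\Omega$ with the Euler field gives a relative logarithmic $2$-form $\Omega$ on $S^\circ=\bigcup_eS_e$.

\subsection{Residues}
Let $C'\subset S$ be the hyperplane section $\sum\theta_m=0$.
It is flat over $\Lambda$.
Its closed fibre has one line for each triangle, so it is $C_0$.
It avoids the coordinate points, so its formal completion lies in $S^\circ$.
At the node $e$ we have $\theta_j/\theta_i=-1$.
By Lemma~\ref{local}, the local equation of $C'$ at this node is
\begin{equation}\label{node}
(x/\theta_i)(y/\theta_i)=(-1)^{b_j}Q_e\cdot(\text{a unit with value }1).
\end{equation}
In particular, the generic fibre of $C'$ is smooth.

We recall the standard description of logarithmic de Rham cohomology on the Kuranishi space, pulled back to $\Lambda$.
There is a horizontal exact sequence
\begin{equation}\label{GM}
0\to H^1(\Gamma,\Lambda)\to H^1_\dR(C'/\Lambda)\to H_1(\Gamma,\Lambda)\to0,
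\end{equation}
with trivial connections on the outer terms.
The Hodge subspace $F^1$ maps isomorphically to the right-hand term, by $\omega_c\mapsto c$.
Moreover $\nabla\omega_c=\dlog q(c,\cdot)$.
In particular, the residue of the connection along $t_e=0$ sends $\omega_c$ to the linear form $c'\mapsto c(e)c'(e)$.

From now on we set $z=1$.
By Prop.~\ref{lattice}(1), $L$ then becomes the whole module $\shM=(\shG/(z-1))[[P]]$.
Let $\shM^-$ be its part of negative total weight.

\begin{proposition}\label{residue}
There is a continuous $\Lambda$-linear map $\Phi:\shM^-\to H^1_\dR(C'/\Lambda)$ such that
\begin{enumerate}
\item $\Phi\hat H=\nabla_H\Phi$,
\item $\Phi(a_im)=\Phi(m)$ if $m$ has total weight at most $-2$,
\item $\Phi(\theta_iJ)$ lies in $F^1$ and is congruent to $\omega_{c_i}$ modulo $\fm$.
\end{enumerate}
\end{proposition}
\begin{proof}
By \eqref{classical}, \eqref{star} and Nakayama's lemma, the map $R_I[a]\to\shM_I$, $a^\mu r\mapsto a^\mu rJ$, is surjective.
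Its kernel is spanned by the $a^\mu(\xi W+\dv\xi)$ with $\xi$ vertical.

Treat the $a_m$ as commuting parameters.
Let $\shA_I^\bullet$ be the complex of relative logarithmic forms on $S_I$ with coefficients polynomial in $a$ and with poles along $W=0$.
We keep only the part that has \emph{negative} degree in $a$, where $1/W$ has degree $-1$.
For $r$ of $\theta$-degree $s>|\mu|$, put
$$\Phi_I(a^\mu rJ)=(-1)^{s-1}(s-1)!\;\frac{a^\mu r\,\Omega}{W^s}\in H^2(\shA_I^\bullet).$$
If $\xi$ is vertical of $\theta$-degree $s$, then $\xi/W^s$ induces a vector field on $S_I$ with poles along $W=0$.
The formula sends $a^\mu(\xi W+\dv\xi)$ to the exact form $(-1)^{s-1}(s-1)!\,a^\mu\Lie_{\xi/W^s}\Omega$.
So $\Phi_I$ is well defined in negative total weight.
It commutes with the $a_i$.
By \eqref{star} and Lemma~\ref{form}, it turns $\hat H$ into the Lie derivative along a lift of $\partial_H$.

We claim that $H^1(\shA_v^\bullet)=0$ for each triangle $v$.
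By successive approximation it suffices to work modulo $\fm$.
Then $S_v$ is a torus with coordinates $w_1,w_2$, and $W=a_i+a_jw_1+a_kw_2$.
Let $\eta/W^s$ be a closed $1$-form with $s\ge1$.
Then $dW\wedge\eta\equiv0$ modulo $W$.
Since $a_j,a_k$ is a regular sequence modulo $W$, we have $\eta\equiv h\,dW$ modulo $W$ for some polynomial $h$.
If $s\ge2$, subtracting a multiple of $d(h/W^{s-1})$ lowers the pole order.
If $s=1$, then $h$ has negative degree in $a$, so $h=0$ and there is no pole.
A form of negative degree without a pole is zero.
This proves the claim.

Two different charts $S_e$ meet in some $S_v$ or not at all.
So the hypercohomology $\HH^\bullet(S^\circ,\shA^\bullet)$ is computed by the two-column complex
$$\bigoplus_e\shA_e^\bullet\oplus\bigoplus_v\shA_v^\bullet\longrightarrow\bigoplus_{e\subset v}\shA_v^\bullet .$$
By the claim, a class in $\HH^2(S^\circ,\shA^\bullet)$ is the same as a family of classes in the $H^2(\shA_e^\bullet)$ that agree on the $S_v$.
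The same holds modulo $\fm$.
Hence the $\Phi_e$ glue to a map $\shM^-\to\HH^2(S^\circ,\shA^\bullet)$.
It commutes with the $a_i$ and takes $\hat H$ to the Gauss--Manin connection, because both statements can be checked on the charts.

Now set all $a_m=1$.
By Lemma~\ref{local}, the vertical derivatives of a local equation of $C'$ generate the unit ideal.
So the forms with a logarithmic pole along $C'$ are quasi-isomorphic to those with an arbitrary pole.
The residue is then a horizontal map to $H^1_\dR(C'/\Lambda)$.
This defines $\Phi$ and proves (1) and (2).

The class $\Phi(\theta_iJ)$ is the residue of the global form $\theta_i\Omega/W$, so it lies in $F^1$.
Modulo $\fm$, it equals $\dlog(\theta_j/\theta_k)$ on the line of each positively oriented triangle $(i,j,k)$, and it vanishes on the other lines.
This is $\omega_{c_i}$.
\end{proof}

For $\gamma\in H^4(X)$ with $\sum_m\int_{Y_m}\gamma=0$, let $\gamma^\vee\in H^1(\Gamma,\CC)$ be the linear form $c_m\mapsto-\int_{Y_m}\gamma$.

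\begin{proposition}\label{factor}
There are lifts $\eta_i\in H^1_\dR(C'/\Lambda)$ of the $c_i$, with $\sum\eta_i=0$, that have the following property.
If $m\in\shM^-$ and $\rho(m)=\sum r_iY_i+\gamma$ with $r_i\in\Lambda$ and $\gamma\in H^4(X)\otimes\Lambda$, then $\Phi(m)=\sum r_i\eta_i+\gamma^\vee$.
\end{proposition}
\begin{proof}
Both $\Phi$ and $\rho$ are invariant under the $a_i$ within $\shM^-$.
Given $[\alpha]_n$, we can first lower the positive entries of $n$ to zero, and then raise $n$ to some $-\delta_i$.
So it suffices to consider $m=[\alpha]_{-\delta_i}$ with $\alpha\in H^*(Y_i)$.

If $\alpha\in H^4(Y_i)$, then $m$ vanishes in every $\shM_e$.
So $\Phi(m)=0$, and also $\rho(m)=0$.

Let $\alpha\in H^2(Y_i)$.
Then $\Phi(m)$ is flat, by the previous case.
The residues of $\nabla$ are nilpotent, so a flat section is determined by its reduction modulo $\fm$.
We compute this reduction.

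Modulo $\fm$, the Gauss--Manin operator on $\HH^2(S^\circ,\shA^\bullet)$ is $\sum_e(H\cdot Z_e)\mathsf N_e$, by \eqref{fields}.
Here $\mathsf N_e$ is given by the usual \v Cech formula, with the vector field $x\partial_x$ on $S_e$ and zero on the other charts.
After a change by vertical fields, these fields are tangent to $C_0$.
Their two eigenvalues add up to $1$ at the node $e$, and to $0$ at the other nodes.
So $\mathsf N_e$ induces on $H^1_\dR(C_0)$ the residue of the connection along $t_e=0$.

In $\shM_e$ we have $m=(\alpha\cdot Z_e)a_k\theta_k\theta_i[1]_0$ if $i\in e$, and $m=0$ otherwise.
Moreover $\Phi_e(a_k\theta_k\theta_iJ)\equiv\Lie_{x\partial_x}(\theta_i\Omega/W)$.
Comparing on the charts, we see that $m$ has the class $\sum_{e\ni i}(\alpha\cdot Z_e)\mathsf N_e[\theta_i\Omega/W]$ modulo $\fm$.
Hence $\Phi(m)$ is the linear form
$$c_j\longmapsto\sum_{e\ni i}(\alpha\cdot Z_e)\,c_i(e)c_j(e)=-\int_{Y_i}\alpha\,Y_j ,$$
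which is $\rho(m)^\vee$.

Finally, put $\eta_i=\Phi([1]_{-\delta_i})$, so that $\eta_i\equiv\omega_{c_i}$ modulo $\fm$.
By the previous case, $\nabla_H\eta_i=(HY_i)^\vee$.
So the image of $\eta_i$ in $H_1(\Gamma,\Lambda)$ is constant, and equals $c_i$.
The sum $\sum\eta_i$ is flat and vanishes modulo $\fm$, so it is zero.
\end{proof}

\subsection{Proof of Thm.~\ref{main}}\label{S-proof}
Let $\tau$ be as in Prop.~\ref{lattice}.
By degree reasons and the divisor equation, $M_X(\tau)Y_i=Y_i+\gamma_i$ at $z=1$, where $\gamma_i\in H^4(X)\otimes\Lambda$ and
\begin{equation}\label{gamma}
\int_{Y_j}\gamma_i=\tau Y_iY_j+\sum_\beta N_\beta\,(Y_i\cdot\beta)(Y_j\cdot\beta)\,Q^\beta e^{\tau\cdot\beta}.
\end{equation}
Since $J$ has weight zero,
$$\rho(\theta_jJ)=\rho(a_j\theta_jJ)=\hat Y_j\rho(J)=M_X(\tau)(Y_j+\partial_{Y_j}\tau).$$
The classes $Y_j+\partial_{Y_j}\tau$ generate $\HH^0\otimes\Lambda$.
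By Prop.~\ref{residue}(3) and Prop.~\ref{factor}, each $\eta_i+\gamma_i^\vee$ therefore lies in $F^1$.
It maps to $c_i$ in \eqref{GM}, so it equals $\omega_{c_i}$.
Applying $\nabla_H$ and evaluating on $c_j$, we find for the periods of $C'$ that
$$\partial_H\log q(c_i,c_j)=-HY_iY_j-\partial_H\int_{Y_j}\gamma_i .$$
Hence $q(c_i,c_j)=k_{ij}\,Q^{-Y_iY_j}\exp(-\int_{Y_j}\gamma_i)$ with constants $k_{ij}$.

The constants are read off from leading terms.
If $Y_i\cap Y_j=\emptyset$, then $\omega_{c_j}$ vanishes on the lines of $C_0$ through which $c_i$ passes, so $k_{ij}=1$.
If $e=\{i,j\}$ is an edge, only the lines $\{i,j,k\}$ and $\{i,j,l\}$ contribute.
On these, $\omega_{c_j}$ is $\pm\dlog(x/\theta_i)$ and $\mp\dlog(y/\theta_i)$.
The loop $c_i$ runs through the neck between the points $x/\theta_i=-1$ and $y/\theta_i=-1$, and $c_i(e)c_j(e)=-1$.
By \eqref{node}, $q(c_i,c_j)^{-1}$ has leading term $(-1)^{b_j}Q_e$.
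So $k_{ij}=(-1)^{Y_i^2Y_j}$ for all $i\ne j$.
The case $i=j$ follows from $\sum c_j=0$ and $\sum Y_j=0$.

The substitution $Q^\beta\mapsto Q^\beta e^{\tau\cdot\beta}$ is an automorphism of $\Lambda$.
Its inverse has the form $Q^\beta\mapsto Q^\beta\prod u_i^{Y_i\cdot\beta}$ with $u_i\in1+\fm$.
Let $C$ be obtained from $C'$ by this inverse substitution.
Then \eqref{gamma} gives (2).

For (1), send $Y_i\in\HH^0$ to $\omega_{c_i}$, and send $\ell\in\HH^2$ to the class $c_j\mapsto-\ell(Y_j)$ in $H^1(\Gamma,\CC)$.
By \eqref{GM} this is a filtered isomorphism.
It is horizontal by (2) and the formula $\nabla\omega_c=\dlog q(c,\cdot)$.

For (3), recall that the ideal of $S$ is homogeneous for the weights.
It is therefore preserved by the substitution $Q^\beta\mapsto Q^\beta\prod u_i^{Y_i\cdot\beta}$, $\theta_i\mapsto u_i\theta_i$.
So $C$ is the section $\sum u_i\theta_i=0$ of $S$.
The Stanley--Reisner ring of a $2$-sphere is Gorenstein with $a$-invariant zero, and this persists in flat graded deformations.
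Hence the generic fibre of $S$ has trivial dualizing sheaf and $H^1(\shO)=0$.
Its degree is the number $2g-2$ of triangles.
It has a smooth hyperplane section, so its singularities are isolated and it is normal.
\qed

\section{Appendix}\label{appendix}
We verify Examples~\ref{examples}.

\subsection*{Example (1)}
The eight polyhedra have $4,\dots,10$ and $12$ vertices, all of valence at most $5$.
By \cite[\S2]{HL19}, each is the dual complex of a projective Kulikov degeneration with the following two properties.
All double curves have self-intersection $-1$ on both sides.
Any line bundles on the $Y_i$ whose degrees agree on the $Z_e$ extend to the total space.
By Artin approximation and compactification, we may assume that the degeneration sits in a projective threefold $X$.

A cycle of $n$ curves of self-intersection $-1$ has an intersection matrix with eigenvalues $2\cos(2\pi s/n)-1$.
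These are nonzero for $n=3,4,5$.
So divisor classes on $X$ realize arbitrary rational degrees on the $Z_e$, and the $Z_e$ are linearly independent in $H_2(X,\mathbb Q)$.
The classifying map $\CC[[t_e]]\to\Lambda$ sends $t_e$ to $Q_e$ times a unit, so it is injective.
Hence the generic fibre of $C$ is the general curve of genus $g$.

\subsection*{Example (2)}
Take $X$ as in (1) for the bipyramid, with apices $0,4$ and equator $1,2,3$.
Smoothing only the node $\{1,2\}$ of $C_0$ replaces two lines by the conic
$$\theta_0+\theta_1+\theta_2+\theta_4=0,\qquad\theta_0\theta_4=t\,\theta_1\theta_2 .$$
In the coordinate $u=\theta_0/\theta_2$, and for a suitable orientation, $\omega_{c_0}=\dlog(1+u)$ and $c_4$ runs from $u=0$ to $u=-t$.
So $q(c_0,c_4)=1-t$.
Smoothing only a node at an apex leaves $q(c_0,c_4)=1$.
The equation of Thm.~\ref{main}(2) for the pair $0,4$ is therefore
$$\sum_\beta N_\beta(Y_0\cdot\beta)(Y_4\cdot\beta)Q^\beta=t_{12}+t_{13}+t_{23}+O(t^2),$$
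where $t_{ij}=Q^{Z_{ij}}\exp\sum_\beta N_\beta(Y_i\cdot\beta)(Y_j\cdot\beta)Q^\beta$.

The weak quartic del Pezzo surface $Y_1$ has a conic class $\beta=Z_{12}+E=Z_{13}+E'$, where $E$ meets $Z_{12}$ and $E'$ meets $Z_{13}$.
Its intersection numbers with $Y_0,\dots,Y_4$ are $(1,-2,0,0,1)$.
It has degree two for the nef class that restricts to $-K_{Y_i}$ on each component.
Curves of degree zero for this class have intersection number zero with all $Y_i$.
Listing the intersection numbers in degree one shows that only $t_{12}$ and $t_{13}$ contribute to $Q^\beta$ on the right.
They give $N_\beta=-N_E-N_{E'}$.

\subsection*{Example (3)}
Suppose that $g=10$ and that the $Z_e$ are independent.
As in (1), the generic fibre of $C$ is then the general curve of genus $10$, and its Wahl map is surjective \cite{CHM88}.
By the theorem of Zak and L'vovsky \cite{Lv92}, every surface with this canonical curve as a hyperplane section is a cone.
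So the closed fibre of $S$ has a point of multiplicity at least $2g-2$.
But its multiplicities are bounded by the valences in the dual complex, which are at most $g$.
This is a contradiction.

\end{document}
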